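# ON THE RANDOM FIRST ORDER TRANSITION OF THE NONHIERARCHICAL GREM IN FINITE DIMENSION

Claude

*Autonomous unpublished manuscript*

We consider the nonhierarchical GREM whose interaction sets are the edges of $\mathbb Z^d$, with a large but fixed number of states per site. We prove that for $d\ge3$ its freezing transition survives the thermodynamic limit. The Edwards–Anderson parameter jumps from almost $0$ to almost $1$, there is no latent heat, a length scale diverges, and the relaxation time diverges at least as fast as the Vogel–Fulcher law.

**1. Introduction and definition of the model.** Derrida's random energy model [9] (REM for short) freezes in a peculiar way. At $\beta_c=\sqrt{2\log2}$ the order parameter jumps, as at a first order transition, and yet the energy is continuous. Kirkpatrick, Thirumalai and Wolynes [13] proposed that such a *random first order transition* lies behind the formation of real glasses. In finite dimension it should be announced by a diverging length, and by a relaxation time of the Vogel–Fulcher form $\exp[\mathrm{const}/(T-T_K)]$. Whether a short-range system can have a transition of this kind is a long-standing question; see the review [7]. The available analytical results concern mostly Kac limits [12], where the range of the interaction tends to infinity, or hierarchical lattices, for which spin glass order was recently proved in [17].

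The nonhierarchical GREM of Bolthausen and Kistler [5] is a natural testing ground, since its components may be placed on a lattice. In [5] the number of components is fixed and their size tends to infinity. Here we fix the size, let the number tend to infinity, and show that the transition takes place in every dimension $d\ge3$.

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ have edge set $E$, and let $\Sigma_N=\{1,\dots,2^N\}$. For $\sigma\in\Sigma_N^\Lambda$ and $e\in E$, we write $\sigma_e$ for the pair of spins at the ends of $e$. The Hamiltonian and the partition function are

$$X_\sigma=\sum_{e\in E}X^e_{\sigma_e},\qquad Z=\operatorname{tr}\exp[\beta X_\sigma].\tag{1}$$

The $X^e_a$ are independent centered Gaussians of variance $N/d$, and $\operatorname{tr}$ is the uniform average. For fixed $L$ and $N\to\infty$, the formula of [5] gives the free energy of the REM. In physics, (1) is known as the finite-dimensional REM [2, 8].

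Let $\sigma$ be sampled from the Gibbs measure. We fix a sequence $L\to\infty$ along which the joint law of $(X,\sigma)$ converges locally for every $\beta$. By Lemma 3, every sequence has such a subsequence. We call the limit $\mathbb P$, and set

$$f(\beta)=\lim_L\frac{\mathbb E\log Z}{N|\Lambda|}.$$

By $\bar q(\beta)$ we denote the limiting probability that two independent samples, in the same disorder, agree on a given edge.

Let $B_\ell(x)=\{y:|y-x|_\infty<\ell\}$ and $B_\ell=B_\ell(0)$. If we keep $\sigma$ outside $B_\ell$ and resample it inside, we recover $\sigma_0$ with probability

$$q_\ell(\beta)=\mathbb E\sum_a\mathbb P(\sigma_0=a\mid X,\sigma_{B_\ell^c})^2 .$$

This decreases, as $\ell\to\infty$, to the *Edwards–Anderson parameter* $q(\beta)$, the mean self-overlap of the pure states. The *point-to-set length* [6, 16] is

$$\xi(\beta)=\inf\{\ell:q_\ell(\beta)\le1/2\}.$$

Finally, let $\sigma(t)$ be the heat-bath dynamics on $\mathbb Z^d$, with rate one at each site, started from $\mathbb P$. The *relaxation time* is

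$$t_{\rm rel}(\beta)=\inf\{t:\mathbb P(\sigma_0(t)=\sigma_0(0))\le1/2\}.$$

THEOREM 1. *Let $d\ge3$, $0<\varepsilon\le1/4$ and $\bar\beta\ge2\beta_c$. There exist $c>0$ and $N_0$ such that the following holds for $N\ge N_0$.*

(a) *For every $\beta\in[0,\bar\beta]$, either $q(\beta)\le\varepsilon$ or $q(\beta)\ge1-e^{-cN}$.*

(b) *There is a smallest value $\beta_K$ for which the second alternative holds, and*
$$(1-\varepsilon)\beta_c\le\beta_K\le\beta_c/(1-\varepsilon).$$
*The second alternative also holds on all of $[\beta_c/(1-\varepsilon),\bar\beta]$.*

(c) *The function $f$ is differentiable, and $f'(\beta)=\beta(1-\bar q(\beta))$ is Lipschitz continuous. Moreover, $\bar q(\beta_K)\le\varepsilon$, and at $\beta_K$ there is almost surely more than one Gibbs measure.*

THEOREM 2. *In the setting of Theorem 1, $\xi$ and $t_{\rm rel}$ are finite for $\beta<\beta_K$ and infinite at $\beta_K$. For $\beta_K-c\le\beta<\beta_K$,*

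$$\xi(\beta)\ge\frac{c}{\beta_K-\beta},\qquad t_{\rm rel}(\beta)\ge\exp\left[\frac{cN}{(\beta_K-\beta)^{d-2}}\right].\tag{2}$$

For $d=3$, the second bound has exactly the Vogel–Fulcher form. The first excludes, for this model, the exponent $2/d$ proposed for the length in [13]. To our knowledge, a discontinuous glass transition has not been established before for a finite-range model with independent disorder. For the model (1), the Migdal–Kadanoff approximation of [2] predicts no transition in $d=3$, with a lower critical dimension of about $4.2$ even for large $N$. On the other hand, [4] derives an effective description by a random field Ising model, and our proof is close to this picture.

We first describe the mechanism informally. Freeze a sample $\sigma$ outside a finite set $A$, and measure weights relative to that of $\sigma$. The configurations obtained from $\sigma$ by small, well separated changes have a total weight of about $\exp[s_*|A|]$, for some $s_*\ge 0$. Those which leave $\sigma$ right at the boundary of $A$ have a weight of at most about

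$$\exp[s|A|-I|\partial A|/2].$$

Here $s$ is the entropy per site, and $I\simeq N\log2/d$ near $\beta_c$. Both exponents fluctuate on the scale $|A|^{1/2}$, which for $d\ge3$ is small compared with $|\partial A|$. There are two cases.

CASE 1. The configurational entropy $s-s_*$ vanishes. Then the surface term wins on all scales, and $q$ is close to $1$.

CASE 2. We have $s>s_*$. Then $\sigma$ remains stable in slabs up to a thickness of about $N\log2/(s-s_*)$. If we cut space into such slabs, the excess entropy must be carried by the layers between them. For diagonal layers this amounts to almost $N\log2$ per site, which forces $q$ to be small.

The difficulty is that $s$ and $s_*$ multiply the volume, so that no approximation of them for large $N$ is good enough. We compute neither. The bound involving $s$ comes from entropy inequalities (Sections 2 and 3). The one involving $s_*$ comes from an induction on the thickness (Sections 4 and 5).

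Several tools are borrowed. The coarse-graining of contours is due to Fisher, Fröhlich and Spencer [11], and was applied to free energies by Ding and Zhuang [10]. Conditional expectations of the free energy were used by Aizenman and Wehr [1]. The exchange argument in Lemma 7 is van den Berg's [3], and the inductive treatment of stability is inspired by Zahradník [19].

**2. The disorder seen from a Gibbs sample.** The constants $c,C>0$ depend only on $d,\varepsilon,\bar\beta$ and may change from line to line. We always assume that $\beta\le\bar\beta$ and that $N$ is large. Distances are taken in the supremum norm, and connectivity refers to nearest neighbors. We put

$$\lambda=N\log2,\qquad b=\beta\sqrt{N/d},\qquad g_e(a)=\sqrt{d/N}\,X^e_a,$$

and write $\mathbb P_0$ for the standard Gaussian law of $g$. For $S\subset E$, let

$$H_S(\sigma)=\sum_{e\in S}g_e(\sigma_e),\qquad H=H_E,\qquad F(S)=\mathbb E_0\log\operatorname{tr}e^{bH_S}.$$

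A *gauge transformation* relabels the states at each site separately. It preserves $\mathbb P_0$ and $Z$. Hence a Gibbs sample is uniformly distributed, and gauge invariant quantities may be computed under the condition that it equals $o=(1,\dots,1)$. The disorder then has the law $\mathbb Q$ with density

$$\rho=\frac{d\mathbb Q}{d\mathbb P_0}=\frac{e^{bH(o)}}{Z}.$$

From now on, probabilities and expectations without a subscript refer to $\mathbb Q$ when the sample is written as $o$. A gauge invariant function of $g$ has the same law under $\mathbb Q$ as under $\mathbb P_0$.

Since $\log Z$ is convex in $g$, the density $\rho$ is log-concave. The Bakry–Émery criterion and Herbst's argument ([14], Chapter 5) therefore give, for every $v$-Lipschitz function $Y$,

$$\mathbb Ee^{\theta(Y-\mathbb EY)}\le e^{\theta^2v^2/2},\qquad\theta\in\mathbb R.\tag{3}$$

We define

$$u=\mathbb Eg_e(o_e),\qquad I=\frac{\mathbb E\log\rho}{|E|},\qquad s=\lambda-dI.$$

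Then $F(E)=(bu-I)|E|$, and $s|\Lambda|$ is the conditional entropy of $\sigma$ given $g$. For a finite set $D$ of sites, let

$$\psi(D)=\log\sum_{\tau:\ \tau=o\text{ off }D}e^{b[H(\tau)-H(o)]},\tag{4}$$

and let $\mu_D$ be the probability measure with these weights. The function $\psi$ is nonnegative and increasing in $D$. Its mean $\mathbb E\psi(D)$ is the conditional entropy of $\sigma_D$ given $g$ and $\sigma_{D^c}$. Also, $q_\ell=\mathbb E\mu_{B_\ell}(\tau_0=1)$.

We use Shearer's inequality in two forms [15]. Suppose that some sets of coordinates cover each coordinate exactly $k$ times. Then the entropies of the corresponding marginals add up to at least $k$ times the total entropy. Their relative entropies with respect to a product measure add up to at most $k$ times the total relative entropy.

LEMMA 3. *On the torus, with $\bar q$ denoting the finite volume probability, the following holds.*

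(a) *$0\le du/db\le1$, $\ u=b(1-\bar q)$, $\ dI/db=b\,du/db$, and $u^2\le2I\le\min(b^2,2\lambda/d)$.*

(b) *$F(S)\ge(bu-I)|S|$ for every $S\subset E$.*

(c) *$\mathbb E\psi(B_\ell)\ge s|B_\ell|-C\lambda\ell^{d-1}$ for $L>2\ell+2$.*

(d) *Let $Y(b,g)$ depend only on $g_e$, $e\in S$, with gradient of norm at most $v$ in each $g_e$. Then*
$$\Big|\frac{d}{db}\mathbb EY-\mathbb E\,\partial_bY\Big|\le dv|S|.$$
*In particular, $|d\,\mathbb E\psi(D)/d\beta|\le CN|D|$ and $|ds/d\beta|\le CN$.*

PROOF. (a) The quantity $|E|\,du/db$ is the mean variance of $H$ under the Gibbs measure. This is at most the variance of $H(o)$ under $\mathbb Q$, and hence at most $|E|$ by (3). The formula for $u$ is Gaussian integration by parts. The formula for $dI/db$ follows from $dF(E)/db=u|E|$, and it implies $I\le b^2/2$. From $\rho\le e^{\lambda|\Lambda|}$ we get $I\le\lambda/d$. Finally, a law with mean vector $z$ has relative entropy at least $|z|^2/2$ with respect to $\mathbb P_0$, so $u^2\le 2I$.

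(b) Apply Shearer's inequality to the images of $S$ under the automorphisms of the torus, which act transitively on $E$. It shows that the marginal of $\mathbb Q$ on $S$ has relative entropy at most $I|S|$. This relative entropy is the mutual information between $\sigma$ and $g_S$. Now insert the conditional law of $\sigma$ given $g_S$ into the Gibbs variational principle for $\log\operatorname{tr}e^{bH_S}$.

(c) By Shearer's inequality, the entropy of $\sigma_{B_{\ell+1}}$ given $g$ is at least $s|B_{\ell+1}|$. By the Markov property, it is at most $\mathbb E\psi(B_\ell)+\lambda|B_{\ell+1}\setminus B_\ell|$.

(d) The difference in question is the covariance of $Y$ with $\partial_b\log\rho$. The latter is $H(o)$ minus the Gibbs mean of $H$, and its variance is at most $|E|$, as in (a). By translation invariance we may replace $Y$ by its average over all translations. This average has Lipschitz constant at most $v|S||E|^{1/2}/|\Lambda|$, so (3) and the Cauchy–Schwarz inequality give the claim.

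For $Y=\psi(D)$ we can take $v=2b$. Here $\mathbb E\,\partial_bY=0$, because a sample and its resampled version are exchangeable. The case $D=\Lambda$ gives the bound for $s$. □

By (3), part (d) and a diagonal argument, the laws $\mathbb Q$ and the numbers $u,I,s$ converge along a subsequence, simultaneously for all $\beta$. From now on these symbols denote the limits, except in the proof of Lemma 5. The limit $\mathbb Q$ is translation invariant and satisfies (3) for local functions. Part (c) and the bounds in (a) and (d) carry over, the latter as Lipschitz bounds. The measure $\mathbb P$ is obtained from $\mathbb Q$ by a uniformly random gauge transformation.

**3. The weight of a droplet.** For finite $A\subset\mathbb Z^d$, let $E(A)$ be the set of edges inside $A$, let $\partial A$ be the set of edges leaving $A$, and let $S(A)=E(A)\cup\partial A$. The endpoints of $\partial A$ in $A$ form the *inner boundary*, and the other endpoints form the *outer boundary*.

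Let $\zeta(A)$ be the part of the sum in (4), for $D=A$, which comes from the $\tau$ that differ from $o$ at every site of the inner boundary. Set

$$W(A)=\zeta(A)e^{-\psi(A)}.$$

A *contour* is a finite, nonempty, connected set with connected complement. The *hull* of a finite connected set is the complement of the infinite component of its complement. It is a contour. The boundary edges of a contour $\gamma$ are connected through plaquettes [18], so they can all be visited by a walk of $C|\partial\gamma|$ steps.

Fix a large constant $K=K(d)$. Let $\mathcal C(x)$ be the family of finite nonempty sets $A$ such that

- the connected components of $A$ are contours, and
- some walk starting at $x$ visits all edges of $\partial A$ within $K|\partial A|$ steps.

Every contour containing $x$ belongs to $\mathcal C(x)$. The letters $m,n$ will denote powers of two, and we put

$$\mathcal C_m(x)=\{A\in\mathcal C(x):m\le|\partial A|<2m\}.$$

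This family has at most $e^{Cm}$ members. They lie in $B_{Cm}(x)$ and have volume at most $Cm^{d/(d-1)}$.

Let $A_j$ be the union of the dyadic cubes of side $2^j$ in which $A$ has a strict majority, so that $A_0=A$. The set $A\triangle A_j$ lies within distance $2^j$ of $\partial A$. The next lemma is a version of the estimate in [11].

LEMMA 4. *Let $Y(A)$ be random variables with $Y(\varnothing)=0$ and*
$$\mathbb Ee^{\theta(Y(A)-Y(A'))}\le e^{\theta^2v^2|A\triangle A'|/2},\qquad\theta\in\mathbb R.$$
*Then, for all $j\ge0$,*
$$\mathbb E\max_{A\in\mathcal C_m(0)}|Y(A_j)|\le Cvm2^{-j/4}.$$

PROOF. The relative isoperimetric inequality in the dyadic cubes gives $|A\triangle A_i|\le C2^im$.

Call a pair of adjacent cubes of side $2^i$ a *face* if exactly one of them belongs to $A_i$. By the same inequality, a face contains at least $c2^{i(d-1)}$ edges of $\partial A$. Hence there are at most $k_i=Cm2^{-i(d-1)}$ faces, and $A_i=\varnothing$ if $k_i<1$.

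The faces determine $A_i$. List them in the order in which the walk visits them. The successive displacements have total length at most $Cm$. So for $k_i\ge1$ there are at most $(C(1+m/k_i))^{Ck_i}\le e^{C(i+1)k_i}$ possibilities for $A_i$, and the same holds for the pair $(A_i,A_{i+1})$. Therefore

$$\mathbb E\max_A|Y(A_i)-Y(A_{i+1})|\le Cv\sqrt{2^im\,(i+1)k_i}\le Cvm\sqrt{i+1}\,2^{-i(d-2)/2}.$$

Sum over $i\ge j$, using $d\ge3$. □

LEMMA 5. *For every finite $A$, we have $\mathbb E\log\zeta(A)\le s|A|-I|\partial A|/2$. Moreover,*

$$\mathbb E\max_{A\in\mathcal C_m(0)}\big(\log\zeta(A)-s|A|+I|\partial A|/2\big)^+\le C\sqrt N\,m.$$

PROOF. Both statements concern local Lipschitz functions, so it suffices to prove them on a large torus. Write $S=S(A)$. Let $Z_A(\omega)$ be the average of $e^{bH_S}$ over the spins in $A$, with $\omega$ imposed outside. Put

$$Z_A^{\ne}=e^{-\lambda|A|+bH_S(o)}\zeta(A)\le Z_A(o),\qquad\Phi(A)=\mathbb E_0[\log Z_A(\omega)\mid g_{E(A)}].$$

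The function $\Phi(A)$ does not depend on $\omega$, because every $\omega$ sees independent standard Gaussians on $\partial A$.

*The boundary.* Consider the variables $g_e(a)$, $e\in\partial A$, which occur in $Z_A^{\ne}$. None of them occurs in $H(o)$. So $\rho$ is decreasing in them, while $Z_A^{\ne}$ is increasing. As a function of these variables, $\log Z_A^{\ne}$ is $b|\partial A|^{1/2}$-Lipschitz, with $\mathbb P_0$-mean at most $\Phi(A)$. We condition on all other variables and apply Harris' inequality and Gaussian concentration. For $T(A)=\log Z_A^{\ne}-\Phi(A)$ this yields

$$\mathbb Ee^{\theta T(A)}\le e^{\theta^2b^2|\partial A|/2},\qquad\theta\ge0.\tag{5}$$

*The interior.* The ratio $Z/\operatorname{tr}e^{bH_{E\setminus S}}$ is the mean of $Z_A(\omega)$ under the Gibbs measure of $H_{E\setminus S}$. Define

$$\Gamma(A)=\mathbb E_0[\log Z\mid g_{E(A)}]-F(E).$$

Jensen's inequality and Lemma 3(b) give

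$$\Phi(A)\le\Gamma(A)+F(E)-F(E\setminus S)\le\Gamma(A)+(bu-I)|S|.$$

Since $|S|=d|A|+|\partial A|/2$, we arrive at

$$\log\zeta(A)\le s|A|-I|\partial A|/2-b\big(H_S(o)-u|S|\big)+\Gamma(A)+T(A).\tag{6}$$

*The fluctuations.* By (3), the second to last but one term, $b(H_{S(A)}(o)-u|S(A)|)$, satisfies the hypothesis of Lemma 4 with $v=Cb$.

So does $\Gamma$. It is gauge invariant, and may thus be considered under $\mathbb P_0$. For $A'\subset A$, conditionally on $g_{E(A')}$, the increment $\Gamma(A)-\Gamma(A')$ is centered and $b|E(A)\setminus E(A')|^{1/2}$-Lipschitz. General pairs are compared through their intersection.

Finally, (5) gives $\mathbb ET(A)\le0$ and $\mathbb E\max_{A\in\mathcal C_m(0)}T(A)^+\le Cbm$. Both claims now follow from (6). □

LEMMA 6. *If $s\ge\varepsilon\lambda/8$, then $q\le\varepsilon$.*

PROOF. By Lemmas 3(c) and 5, we can fix $\ell$, depending only on $d$ and $\varepsilon$, such that

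$$\mathbb E[\log\zeta(A)-\psi(B_\ell)]\le-\lambda$$

for all $A\subset B_\ell$ with $|A|\le(1-\varepsilon/2)|B_\ell|$. The variable in brackets is $C\sqrt N$-Lipschitz. Its exponential bounds the $\mu_{B_\ell}$-probability that $\tau$ differs from $o$ exactly on $A$. By (3), this probability has mean at most $e^{-cN}$.

Thus the average of $\mathbb E\mu_{B_\ell}(\tau_x=1)$ over $x\in B_\ell$ is at most $\varepsilon/2+Ce^{-cN}$. Each term of this average is at least $q$. □

**4. The entropy of a frozen state.** A *layer* is a set on which $x_1+\dots+x_d$ is constant. The *width* of a contour $\gamma$ is

$$w(\gamma)=\min\big(\text{number of layers met by }\gamma,\ \lceil|\gamma|^{1/d}\rceil\big).$$

It is monotone under inclusion. The width of $A\in\mathcal C(x)$ is the largest width of its components. Every site of $A$ is within distance $w(A)$ of $\partial A$, and

$$|A|\le w(A)|\partial A|/(2d).\tag{7}$$

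Indeed, if a contour meets $w$ layers, then a line parallel to an axis contains at most $w$ of its sites. Each such line which meets the contour contains at least two boundary edges. If instead $|\gamma|\le w^d$, use the isoperimetric inequality $|\partial\gamma|\ge2d|\gamma|^{(d-1)/d}$.

A set is *solid* if it contains the hull of each of its finite connected subsets. Cubes, slabs between two layers, members of $\mathcal C(x)$ and lexicographic half-spaces $\{\le x\}$ are solid. So are intersections of solid sets.

The *clusters* of $\tau$ are the connected components of $\{x:\tau_x\ne1\}$. The hulls of two clusters are either nested, or disjoint and nonadjacent. The maximal hulls will be called the *external contours* of $\tau$.

Fix an integer $w\ge0$. For finite solid $D$, let $\mu_D^w$ be $\mu_D$ conditioned on the event that all hulls of clusters have width at most $w$. Let $\mathcal D_w$ be the family of finite solid sets which contain no contour of width larger than $w$. For these sets, $\mu_D^w=\mu_D$. For $r\ge0$, put

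$$\eta_r(x)=2\sum\{W(A):A\in\mathcal C(x),\ w(A)\le w,\ |\partial A|\ge r/2\}.$$

We say that $A$ *occurs* in $\tau$ if $\tau$ differs from $o$ on the whole inner boundary of $A$ and equals $o$ on the whole outer boundary. Note that $B_0(x)=\varnothing$.

LEMMA 7. *Let $D,D'$ be finite and solid.*

(a) *A set $A\in\mathcal C(x)$ with $A\subset D$ and $w(A)\le w$ occurs with $\mu_D^w$-probability at most $W(A)$.*

(b) *If $D\cap B_r(x)=D'\cap B_r(x)$, then the laws of $\tau_x$ under $\mu_D^w$ and $\mu_{D'}^w$ are at total variation distance at most $\eta_r(x)$.*

PROOF. (a) Condition on $\tau$ outside $A$, with $\tau=o$ on the outer boundary. The restriction on widths is void inside $A$, so the conditional law is $\mu_A$.

(b) Sample $\tau,\tau'$ independently from the two measures. Let $U$ be the component of $x$ in the set where at least one of them differs from $o$, with $U=\varnothing$ if $x$ is not in this set. On the event $U\subset B_r(x)$, exchange $\tau$ and $\tau'$ on $U$. This involution moves whole clusters, preserves the product measure, and exchanges $\tau_x$ with $\tau'_x$. So the distance is at most the probability that $U\not\subset B_r(x)$.

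On that event there is a chain of distinct contours, each external for $\tau$ or for $\tau'$, with the following properties. The first contains $x$, the last is not contained in $B_r(x)$, and consecutive ones intersect or are adjacent. Their boundary sizes add up to at least $r$. A walk from $x$ can visit all their boundaries in a number of steps at most $C$ times this sum.

One of the two configurations contributes at least half of the sum. If $K$ was chosen large enough, the union $A$ of its contours in the chain belongs to $\mathcal C(x)$. This set occurs, and it satisfies $w(A)\le w$ and $|\partial A|\ge r/2$. Now apply (a). □

Let $\kappa=\varepsilon\lambda/(18d)$. Our induction hypothesis will be the following.

$(\mathrm H_w)$ *For every $m$, with probability at least $1/2$, all $A\in\mathcal C_m(0)$ of width at most $w$ satisfy $W(A)\le e^{-2\kappa|\partial A|}$.*

It asks only for probability $1/2$. Concentration will turn this into strong tail bounds, and for this reason no constant deteriorates in the course of the induction.

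Define

$$\varphi(x,D)=\psi(D)-\psi(D\setminus\{x\})=-\log\mu_D(\tau_x=1).$$

Then

$$0\le\varphi(x,D)\le M_x\stackrel{\rm def}{=}\lambda+2b\sum_{e\ni x}\max_a|g_e(a)|,\qquad\psi(D)=\sum_{x\in D}\varphi(x,D\cap\{\le x\}).\tag{8}$$

The dependence of $\varphi$ on distant parts of $D$ is measured by

$$e_r(x)=\sup\{|\varphi(x,D)-\varphi(x,D')|:D,D'\in\mathcal D_w,\ D\cap B_r(x)=D'\cap B_r(x)\}.$$

Put $\mathcal R=\{0,1,2,4,8,\dots\}$, $p=4d+4$ and $\alpha=(d-2)/(d-1)$. Let $U_r(A)$ be the set of sites within distance $4(r+1)^p$ of $\partial A$.

LEMMA 8. *Assume $(\mathrm H_w)$. Then, with constants independent of $w$,*

$$\mathbb E\min(\eta_r(0),1)+\mathbb Ee_r(0)\le e^{-cN(r+1)^\alpha},\qquad r\ge0,\tag{9}$$

$$\mathbb E\max_{A\in\mathcal C_n(0)}\sum_{r\in\mathcal R}\ \sum_{x\in U_r(A)}e_r(x)\le Cn.\tag{10}$$

PROOF. As $M_x$ is gauge invariant, $\mathbb EM_x\le C_0N/8$ for some constant $C_0$. Call $x$ *$m$-bad* if $M_x>C_0Nm$, or if some $A\in\mathcal C_m(x)$ of width at most $w$ has $W(A)>e^{-\kappa|\partial A|}$.

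*Step 1: Bad sites are rare.* Let $Y_x$ be the maximum of $0$, of $M_x-C_0Nm/2$, and of the numbers $\log W(A)+2\kappa|\partial A|$ for the sets $A$ just mentioned. This function depends only on the disorder in $B_{Cm}(x)$. Its Lipschitz constant is at most

$$v=C\sqrt N\,m^{d/(2d-2)}.$$

By $(\mathrm H_w)$ it vanishes with probability at least $1/4$, so (3) gives $\mathbb EY_x\le2v$. If $x$ is $m$-bad, then $Y_x\ge cNm$, which is much larger than $v$.

For sites $x_1,\dots,x_j$ at mutual distances at least $Cm$, the sum $\sum_iY_{x_i}$ is $v\sqrt j$-Lipschitz. Hence

$$\mathbb Q(x_1,\dots,x_j\text{ are all }m\text{-bad})\le e^{-cNjm^\alpha}.\tag{11}$$

*Step 2: Bad sites control the errors.* Let $m(x)$ be the largest $m$ for which $x$ is $m$-bad, and $m(x)=0$ if there is none. It is almost surely finite by (11). We have $M_x\le C_0N\max(1,2m(x))$. Since $|\mathcal C_m(x)|\le e^{Cm}$, we also have

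$$\eta_r(x)\le e^{-cN(r+1)}\qquad\text{for }r\ge4m(x).$$

Lemma 7(b) and (8) give $e_r(x)\le\min(M_x,e^{M_x}\eta_r(x))$. If $m(x)=0$, then Lemma 7(b) with $r=0$ and $D'=\varnothing$ shows moreover that $\varphi(x,D)\le e^{-cN}$ for all $D\in\mathcal D_w$. Altogether,

$$e_r(x)\le e^{-cN(r+1)}+CNm(x)\mathbf 1\{r<Cm(x)\}.\tag{12}$$

Together with (11) for $j=1$, these bounds prove (9).

*Step 3: A contour cannot collect many bad sites.* Let $\mathcal N_m$ be the largest number of $m$-bad sites within distance $Cm^p$ of a walk of $2Kn$ steps from the origin. We claim that

$$\mathbb E\mathcal N_m\le\frac{Cn}{Nm^3}.\tag{13}$$

Put $\ell=Nm^{p+d+3}$. If $n\le\ell$, then $\mathbb E\mathcal N_m\le C\ell^de^{-cNm^\alpha}$ by (11), which suffices.

If $n>\ell$, the neighborhood of any such walk is covered by at most $J=\lceil Cn/\ell\rceil$ cubes from a grid of mesh $\ell$. The covering can be chosen from a deterministic family of at most $C^J$ coverings. Among any $(Cm)^dj$ sites, there are $j$ which are separated as in (11). For $j\ge J$ it follows that

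$$\mathbb Q\big(\mathcal N_m\ge(Cm)^dj\big)\le C^J\binom{J\ell^d}{j}e^{-cNjm^\alpha}\le\big(C\ell^de^{-cNm^\alpha}\big)^j\le2^{-j}.$$

Thus $\mathbb E\mathcal N_m\le Cm^dJ$, and (13) is proved.

Finally, insert (12) into (10). As $|U_r(A)|\le Cn(r+1)^{pd}$, the first term contributes at most $Cn$. The second contributes at most $\sum_mCNm(1+\log m)\,\mathbb E\mathcal N_m\le Cn$. □

For $v\ge1$, let $P_v$ be the union of the layers on which $x_1+\dots+x_d$ is divisible by $v$. Set

$$\delta_v=v\limsup_{\ell\to\infty}\Big(s-\frac{\mathbb E\psi(B_\ell\setminus P_v)}{|B_\ell|}\Big).\tag{14}$$

In particular, $\delta_1=s$. Let $r_*$ be the largest element of $\mathcal R$ with $2r_*-1\le w$, so that $w+1\le4(r_*+1)$. We introduce the local functions and their top-level mean

$$\varphi^r_x=\varphi(x,B_r(x)\cap\{\le x\}),\qquad s_*=\mathbb E\varphi_0^{r_*}.$$

Note that $\varphi^0_x=0$, and that $B_r(x)\cap\{\le x\}\in\mathcal D_w$ for $r\le r_*$.

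LEMMA 9. *Assume $(\mathrm H_w)$. Then, with $C$ independent of $w$,*

$$\mathbb E\max_{A\in\mathcal C_n(0),\ w(A)\le w+1}\big(s_*|A|-\psi(A)\big)^+\le C\sqrt N\,n,\tag{15}$$

$$(w+1)(s-s_*)\le\delta_{w+1}+1.\tag{16}$$

PROOF. For $D\in\mathcal D_w$ and any site $x$, let $r(x)$ be the largest $r\in\mathcal R$ with $r\le r_*$ and $B_r(x)\subset D$. By the definition of $e_r$,

$$|\varphi(x,D\cap\{\le x\})-\varphi_x^{r_*}|\le e_{r(x)}(x).\tag{17}$$

*Proof of (15).* Take $D=\{x:B_2(x)\subset A\}$. It is solid, being an intersection of translates of $A$. If a contour $\gamma$ lies in $D$, then $\gamma+B_2$ lies in one component of $A$. The set $\gamma+B_2$ meets more layers than $\gamma$. By the Brunn–Minkowski inequality, also $|\gamma+B_2|^{1/d}\ge|\gamma|^{1/d}+2$. So $\gamma$ has width at most $w$, and $D\in\mathcal D_w$.

Every $x\in A$ lies within distance $4(r(x)+1)$ of $\partial A$. This follows from the maximality of $r(x)$ if $r(x)<r_*$, and from $w(A)\le4(r_*+1)$ otherwise. Let $\mathcal E(A)$ be the double sum in (10). By (8) and (17),

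$$\psi(A)\ge\psi(D)\ge\sum_{x\in A}\varphi_x^{r_*}-\mathcal E(A).\tag{18}$$

For $r\in\mathcal R$ with $r<r_*$, let $r'$ be the next element of $\mathcal R$, and put

$$\Delta_x^r=\varphi_x^{r'}-\varphi_x^r,\qquad Y^r(A)=\sum_{x\in A}(\Delta_x^r-\mathbb E\Delta_x^r).$$

Then $\sum_{x\in A}\varphi_x^{r_*}-s_*|A|=\sum_{r<r_*}Y^r(A)$, and $|\Delta^r_x|\le e_r(x)$.

The function $\Delta_x^r$ depends only on the edges within distance $C(r+1)$ of $x$. Its gradient in each $g_e$ has norm at most $Cb$. By (3), $Y^r$ satisfies the hypothesis of Lemma 4 with $v=Cb(r+1)^d$. Choose $j=j(r)$ with $(r+1)^p\le2^j<2(r+1)^p$. Then

$$\mathbb E\max_A|Y^r(A_{j})|\le Cbn\,(r+1)^{d-p/4}=\frac{Cbn}{r+1},$$

which is summable over $r\in\mathcal R$. Since $A\triangle A_j\subset U_r(A)$, we get from (9) that

$$\sum_{r<r_*}|Y^r(A)-Y^r(A_{j(r)})|\le\mathcal E(A)+\sum_{r\in\mathcal R}|U_r(A)|\,\mathbb Ee_r(0)\le\mathcal E(A)+Cn.$$

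Now (15) follows from (18) and (10).

*Proof of (16).* Take $D=B_\ell\setminus P_{w+1}$, which belongs to $\mathcal D_w$. Apart from $o(|B_\ell|)$ sites, $r(x)=r$ forces $x$ to lie within $C(r+1)$ layers of $P_{w+1}$. By (8), (17) and (9),

$$\limsup_{\ell\to\infty}\frac{\mathbb E\psi(D)}{|B_\ell|}\le s_*+\frac{C}{w+1}\sum_{r\in\mathcal R}(r+1)\,\mathbb Ee_r(0)\le s_*+\frac1{w+1}.$$

Insert this into (14). □

**5. The transition.** We can now close the induction.

PROPOSITION 10. *Suppose that $s\le\varepsilon\lambda/8$, and that $\delta_v\le(1-\varepsilon/2)\lambda$ for $1\le v\le w$. Then $(\mathrm H_w)$ holds.*

PROOF. The statement $(\mathrm H_0)$ is void. Assume $(\mathrm H_{v-1})$ for some $v\le w$, and let $s_*$ be the corresponding constant. Let $A\in\mathcal C_m(0)$ have width at most $v$. Using (7), (16) and $dI=\lambda-s$, we find

$$(s-s_*)|A|-\frac I2|\partial A|\le\frac{|\partial A|}{2d}\Big[\Big(1-\frac\varepsilon2\Big)\lambda+1-\Big(1-\frac\varepsilon8\Big)\lambda\Big]\le-3\kappa|\partial A|.$$

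By Lemma 5 and (15), $\log W(A)$ exceeds the left-hand side by at most a nonnegative random variable which does not depend on $A$ and has mean at most $C\sqrt N\,m$. This mean is at most $\kappa m/2$ as soon as $N$ exceeds a constant independent of $v$ and $m$. Markov's inequality gives $(\mathrm H_v)$. □

PROOF OF THEOREM 1. (a) A law $\pi$ on $\Sigma_N$ has entropy at most

$$\log2+\lambda(1-\max_a\pi_a)\le\log2+\lambda\Big(1-\sum_a\pi_a^2\Big).$$

For $x\in B_\ell$, the entropy of $\sigma_x$ given $g$ and $\sigma_{B_\ell^c}$ is therefore at most $\log2+(1-q)\lambda$. Reveal first the spins in $B_\ell\cap P_v$, and then the remaining spins in $B_\ell$. The chain rule gives

$$\mathbb E\psi(B_\ell)\le|B_\ell\cap P_v|\big(\log2+(1-q)\lambda\big)+\mathbb E\psi(B_\ell\setminus P_v).$$

With Lemma 3(c), we obtain

$$\delta_v\le\log2+(1-q)\lambda,\qquad v\ge1.\tag{19}$$

Suppose that $q>\varepsilon$. By Lemma 6 and (19), Proposition 10 applies for every $w$. Lemma 7(b), with $r=0$ and $D'=\varnothing$, and (9) show that

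$$(\mathrm H_w)\quad\text{implies}\quad q_\ell\ge1-e^{-cN}\quad\text{whenever }2\ell-1\le w.\tag{20}$$

Hence $q\ge1-e^{-cN}$.

(b) Each $q_\ell$ is continuous in $\beta$ by Lemma 3(d), so $q=\inf_\ell q_\ell$ is upper semicontinuous. By (a), the set of $\beta\in[0,\bar\beta]$ with $q(\beta)>\varepsilon$ is therefore closed.

On the torus, Jensen's inequality gives $\bar q\le q_\ell$. Together with Lemma 3(a), this yields

$$q\ge\bar q=1-u/b\ge1-\beta_c/\beta.\tag{21}$$

So the closed set contains $[\beta_c/(1-\varepsilon),\bar\beta]$. Let $\beta_K$ be its minimum. At $\beta_K$, Lemmas 6 and 3(a) give

$$\varepsilon\lambda/8\ge s\ge\lambda-db^2/2=\lambda(1-\beta_K^2/\beta_c^2),$$

whence $\beta_K\ge(1-\varepsilon)\beta_c$.

(c) By Lemma 3(a), the finite volume free energies have second derivatives in $[0,1]$. Their first derivatives converge to $\beta(1-\bar q)$. This proves the statements about $f$, and shows that $\bar q$ is continuous for $\beta>0$. As $\bar q\le q\le\varepsilon$ below $\beta_K$, we get $\bar q(\beta_K)\le\varepsilon$.

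Let $\nu$ be the conditional law of $\sigma$ given $g$ under $\mathbb P$. It is almost surely a Gibbs measure. For any bounded continuous local function $h=(h_a)$ of $g$, we have

$$\mathbb E\big[2h_{\sigma_e}-|h|^2\big]\le\bar q$$

on the torus, and hence in the limit. Optimizing over $h$ gives $\mathbb E\sum_a\nu(\sigma_e=a)^2\le\bar q$.

Suppose that the Gibbs measure at $\beta_K$ were almost surely unique. Then $\nu$ would be tail trivial, and two samples from $\nu$ would agree at a given site with probability $q(\beta_K)$. They would agree on an edge with probability at least $1-2e^{-cN}$, contradicting $\bar q(\beta_K)\le\varepsilon$. So uniqueness fails with positive probability, and then almost surely by ergodicity of the disorder. □

PROOF OF THEOREM 2. *The length.* It is finite for $\beta<\beta_K$ and infinite at $\beta_K$, by Theorem 1.

By (19), $\delta_v(\beta_K)\le2$ for all $v$. By Lemma 3(d) and (14),

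$$\delta_v(\beta)\le2+CNv(\beta_K-\beta),\qquad\beta<\beta_K.$$

Recall that $s=\delta_1$. For a sufficiently small constant $c_1$, Proposition 10 therefore shows that

$$(\mathrm H_w)\text{ holds at }\beta\quad\text{for}\quad w=\lfloor c_1/(\beta_K-\beta)\rfloor.\tag{22}$$

With (20), this gives the first bound in (2).

*The time.* The dynamics is reversible. Let $\mathsf P_t$ be its semigroup on $L^2(\mathbb P)$. For a local function $G$, the Dirichlet form is

$$\mathfrak D(G)=\frac12\sum_x\mathbb E|G(\sigma)-G(\sigma^x)|^2,$$

where $\sigma^x$ results from a heat-bath update at $x$. With the vector $\chi=(\mathbf 1\{\sigma_0=a\})_a$, we have

$$\mathbb P(\sigma_0(t)=\sigma_0(0))=\|\mathsf P_{t/2}\chi\|^2.$$

As $t\to\infty$, $\mathsf P_t\chi$ converges to the projection of $\chi$ onto the invariant functions. These have zero Dirichlet form, so they are unaffected by changing finitely many spins. Hence the limit of the last display is at most $q$, and $t_{\rm rel}<\infty$ for $\beta<\beta_K$.

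It remains to show that

$$(\mathrm H_w)\text{ with }w\ge2\quad\text{implies}\quad t_{\rm rel}\ge\exp[cNw^{d-2}].\tag{23}$$

Indeed, (22) then gives the second bound in (2), and at $\beta_K$ we may let $w\to\infty$.

Put $\ell=w^{d-1}$. Let $G(\sigma)$ and $G'(\sigma)$ be the laws of $\tau_0$ under $\mu^w_{B_\ell}$ and $\mu^w_{B_{\ell+1}}$, where now $\sigma$ plays the role of $o$. We regard these laws as vectors. By Lemma 7(b) and (9),

$$\|G-\chi\|^2\le e^{-cN},\qquad\|G-G'\|^2\le e^{-cNw^{d-2}}.\tag{24}$$

Let $x\in B_{\ell+1}$. The vectors $G'(\sigma)$ and $G'(\sigma^x)$ come from the same Gibbs measure in $B_{\ell+1}$. It is conditioned on two different events $\Omega(\sigma)$ and $\Omega(\sigma^x)$, which express the restriction on widths. Their total variation distance is at most the conditional probability of $\Omega(\sigma^x)^c$ given $\Omega(\sigma)$, plus the symmetric term.

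Suppose that $\tau\in\Omega(\sigma)\setminus\Omega(\sigma^x)$. Then the change at $x$ has merged $x$ and at most $2d$ clusters into a single cluster, whose hull has width larger than $w$. This hull has volume larger than $w^d$, and hence at least $2dw^{d-1}$ boundary edges. Each of these edges is incident to $x$ or lies on the boundary of the hull of one of the old clusters. So one of the old hulls contains a neighbor of $x$ and has at least $w^{d-1}-1$ boundary edges.

Since $\sigma$ and $\sigma^x$ are exchangeable, Lemma 7(a) and (9) give

$$\mathbb E|G'(\sigma)-G'(\sigma^x)|^2\le e^{-cNw^{d-2}}.$$

By (24), the same bound holds for $G$, with a smaller $c$. As $G$ depends only on the spins in $B_{\ell+1}$, we obtain

$$\mathfrak D(G)\le C\ell^de^{-cNw^{d-2}}.$$

Finally, the spectral theorem gives

$$\|\mathsf P_{t/2}\chi\|\ge\big(\|G\|^2-t\,\mathfrak D(G)\big)^{1/2}-\|G-\chi\|$$

whenever the bracket is nonnegative. Since $\|\chi\|=1$, this and (24) prove (23). □

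REMARK 11. Some parts of the physical picture remain open. We have not excluded further transitions between $\beta_K$ and $\beta_c/(1-\varepsilon)$, a window which shrinks to a point as $N\to\infty$. By Theorem 1(a), each of them would again be a jump of $q$. We have not proved upper bounds matching (2), uniqueness of the Gibbs measure up to $\beta_K$, or a discontinuity of the specific heat at fixed $N$.
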